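\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}

\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The percolation threshold of transitive graphs of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The critical probability $p_c$ of bond percolation on a graph of degree $d$ is at least $1/(d-1)$. We prove that $p_c\leq C/d$, with a universal constant $C$, for every vertex-transitive graph of superlinear growth, as conjectured by Easo and Hutchcroft (2023). We also determine exactly when the lower bound is asymptotically sharp: along a sequence of such graphs, $d\,p_c\to1$ if and only if the smallest edge boundary of a finite set of at least $d/2$ vertices, divided by $d$, tends to infinity. This covers all Cayley graphs of large degree of torsion-free non-cyclic groups. It also covers spread-out percolation on every transitive graph of superlinear growth, which Spanos and Tointon (2024) treated in the case of polynomial growth. A key idea of our proof is to count cuts by means of a random contraction. The resulting inequality holds on any weighted graph.
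\end{abstract}

\maketitle

\section{Introduction}
Throughout, $G=(V,E)$ is an infinite, connected, locally finite simple graph. It is \emph{transitive} if its automorphisms act transitively on $V$. We write $d=d(G)$ for the degree of a regular graph, and $\partial A$ for the set of edges with exactly one endpoint in $A\subseteq V$. A transitive graph has \emph{superlinear growth} if the number of vertices in a ball of radius $r$ is not $O(r)$.

In Bernoulli bond percolation, each edge is open independently with probability $p$. The components of the open subgraph are called \emph{clusters}, and $p_c(G)$ is the infimum of the values of $p$ for which an infinite cluster exists with positive probability. The cluster of a vertex is dominated by a branching process, which gives
\begin{equation}\label{eq:lower}
p_c(G)\geq \frac{1}{d-1}.
\end{equation}
Transitive graphs of linear growth have $p_c=1$ whatever their degree. This paper is about how accurate \eqref{eq:lower} is for all other transitive graphs.

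For several families the bound is known to be asymptotically sharp. Kesten \cite{Kesten} proved this for $\mathbb{Z}^n$ as $n\to\infty$. Another family consists of the \emph{spread-out graphs} $G^{(r)}$, in which two vertices are adjacent if their distance in $G$ is at most $r$. Penrose \cite{Penrose} showed that $p_c(G^{(r)})\sim1/d(G^{(r)})$ as $r\to\infty$ when $G=\mathbb{Z}^n$ with $n\geq2$. Spanos and Tointon \cite{ST} extended this to transitive graphs of superlinear polynomial growth. These proofs depend on detailed knowledge of the geometry of the graphs.

For general transitive graphs of superlinear growth, even the inequality $p_c<1$, conjectured by Benjamini and Schramm \cite{BS}, remained open until the work of Duminil-Copin, Goswami, Raoufi, Severo and Yadin \cite{DGRSY}. Easo, Severo and Tassion \cite{EST} gave a second proof by counting cutsets. Easo and Hutchcroft \cite[Section 7]{EH} conjectured that much more is true, namely that \eqref{eq:lower} is always correct up to a universal factor. Besides the families above, B\"aumler \cite{Baumler} obtained bounds of this order for long-range models on $\mathbb{Z}^n$ with $n\geq3$. Our first result proves the conjecture.

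\begin{theorem}\label{thm:order}
There is a constant $C$ such that $p_c(G)\leq C/d(G)$ for every transitive graph $G$ of superlinear growth.
\end{theorem}

One cannot replace $C$ by $1+o(1)$. In the Cartesian product of $K_n$ and $\mathbb{Z}^2$ with $p=(1+\eps)/n$, each copy of $K_n$ has a giant component, but two neighboring giants are joined with probability only $O(\eps^2)$. Our main result says that bottlenecks of this kind are the only obstruction. Let
\[
\kappa(G)=\min\left\{\abs{\partial A}/d \;:\; d/2\leq\abs{A}<\infty\right\}.
\]

\begin{theorem}\label{thm:sharp}
Let $G_1,G_2,\dots$ be transitive graphs of superlinear growth. Then
\[
d(G_n)\,p_c(G_n)\to1\quad\text{if and only if}\quad\kappa(G_n)\to\infty.
\]
\end{theorem}

If $d$ is large and $\kappa$ is bounded, then the graph splits into sets of $O(d)$ vertices such that every vertex has only $O(1)$ neighbors outside its own set, see Lemma \ref{lemma:atoms}. This is usually easy to rule out.

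\begin{corollary}\label{cor:examples}
Let $G_1,G_2,\dots$ be transitive graphs of superlinear growth with $d(G_n)\to\infty$. Then $p_c(G_n)\sim1/d(G_n)$ in each of the following cases:
\begin{enumerate}[label=\roman*)]
\item $G_n=G^{(n)}$ for a transitive graph $G$,
\item each $G_n$ is a Cayley graph of a torsion-free group,
\item each $G_n$ is also edge-transitive.
\end{enumerate}
\end{corollary}

Our argument has a parallel in Martinsson's work \cite{M} on first-passage percolation on the hypercube. He singles out certain particles of a branching process as \emph{uncontested}. A vertex carries at most one of these, so their expected number is a probability. To bound it from below, he plants a particle and shows that it is uncontested with probability at least $e^{-x}$, where $x$ is the expected number of conflicts along its ancestral line. Our scheme is similar, with cuts in place of particles, but we read the conclusion in the other direction: since a probability is at most $1$, there cannot be many cuts.

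The process in which our cuts compete is a version of Karger's random contraction \cite{Karger}, in which the smallest class moves first. Counting cuts by means of a random procedure that outputs each of them with decent probability goes back to \cite{Karger}, and was applied to percolation in \cite{EST}. Such a count loses a factor $\ln d$ in our setting. We avoid the loss by letting the contraction consult the percolation configuration. Theorem \ref{thm:sharp} requires two applications of the resulting inequality, together with sprinkling in the style of \cite{AKS}.

The paper is organized as follows. Section \ref{sec:contraction} defines the contraction and outlines the proofs. The inequality for uncontested cuts is proved in Section \ref{sec:count}, and Theorem \ref{thm:order} in Section \ref{sec:order}. Section \ref{sec:regular} proves the sharp upper bound for regular graphs under an isoperimetric condition. Section \ref{sec:sharp} completes the proofs of Theorem \ref{thm:sharp} and Corollary \ref{cor:examples}.

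\section{Random contraction, rigid sets, and uncontested cuts}\label{sec:contraction}

In this section $G$ need not be transitive. Give each edge a weight $c_e>0$. We write $c(\Pi)$ for the total weight of an edge set $\Pi$, and put $w(A)=c(\partial A)$. Fix a finite non-empty set $B\subseteq V$ and finitely many disjoint, finite, non-empty subsets of $V\setminus B$, called \emph{parts}. A \emph{candidate} is the union of $B$ with any collection of parts. Finally, fix $\lambda\geq1$ and let $\xi$ be a random set of \emph{marked} edges, where edges are marked independently and
\begin{equation}\label{eq:marks}
\PP(e\in\xi)\leq\lambda c_e.
\end{equation}

The \emph{contraction} starts from the partition of $V$ whose classes are $B$, the parts, and the set $O$ of all remaining vertices. A class is \emph{active} if it contains neither $B$ nor $O$. As long as there are active classes, we take an active class $A$ with the fewest vertices, breaking ties by a fixed rule. We select an edge of $\partial A$ and merge $A$ with the class at its other end. The edge is selected by one of two moves:
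\begin{itemize}
\item a \emph{marked move} selects a uniformly random edge of $\partial A\cap\xi$,
\item a \emph{weighted move} selects $e\in\partial A$ with probability $c_e/w(A)$.
\end{itemize}
If $\partial A\cap\xi$ is non-empty, we make a marked move with probability $1/(2+\lambda w(A))$. In all other cases we make a weighted move.

A candidate $S$ is \emph{uncontested} if the contraction never selects an edge of $\partial S$. A non-empty union of parts $A$ is \emph{heavy} for $S$ if it is contained in $S$ or in $V\setminus S$, and $c(\partial A\cap\partial S)>w(A)/2$. We call $S$ \emph{rigid} if $\partial A\setminus\partial S$ contains a marked edge whenever $A$ is heavy for $S$.

\begin{lemma}\label{lemma:basic}
The following statements hold.
\begin{enumerate}[label=\roman*)]
\item At most one candidate is uncontested.
\item The event that $S$ is rigid is increasing in $\xi$ and depends only on $\xi\setminus\partial S$.
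\item If $S$ is not rigid, then there is a heavy set $A$ such that the candidate $S'=S\triangle A$ has $w(S')<w(S)$, and $\partial S'\setminus\partial S=\partial A\setminus\partial S$ contains no marked edge.
\end{enumerate}
\end{lemma}
\begin{proof}
The contraction ends with two classes. If $S$ is uncontested, then the class of $B$ is contained in $S$ and the class of $O$ in $V\setminus S$. Hence $S$ equals the class of $B$, which proves i). Statement ii) is immediate, and iii) follows from $\partial(S\triangle A)=\partial S\triangle\partial A$.
\end{proof}

\subsection{Outline of proof of Theorems \ref{thm:order} and \ref{thm:sharp}}
Let $g(x)=\ln(2+x)/x$, which is decreasing on $(0,\infty)$. We call a sequence of non-empty finite sets $A_0,A_1,\dots$ \emph{doubling} if $\abs{A_{i+1}}\geq2\abs{A_i}$ for all $i$. Define
\[
I=\max\sum_i g(w(A_i)),
\]
where the maximum is over all doubling sequences of unions of parts. The following theorem, proved in Section \ref{sec:count}, is our counterpart of Martinsson's inequality.

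\begin{theorem}\label{thm:count}
Let $L=16(1+2\ln\lambda)I$. For every candidate $S$,
\[
\PP(S\text{ is uncontested})\geq\PP(S\text{ is rigid})\,e^{-Lw(S)}.
\]
\end{theorem}

We will apply it in the following form.

\begin{corollary}\label{cor:peierls}
Suppose that $\xi$ is an increasing function of a family of independent random variables. For each candidate $S$, let $D_S$ be a decreasing event in these variables with $\PP(D_S)\leq e^{-bw(S)}$, where $b\geq32(1+2\ln\lambda)I$. Then
\[
\PP(D_S\text{ occurs for some rigid }S)\leq\exp\Big(-\frac b2\min_S w(S)\Big).
\]
\end{corollary}
\begin{proof}
By Harris' inequality, the left-hand side is at most $\sum_S\PP(S\text{ is rigid})e^{-bw(S)}$. Theorem \ref{thm:count} and Lemma \ref{lemma:basic} i) give $\sum_S\PP(S\text{ is rigid})e^{-bw(S)/2}\leq1$.
\end{proof}

Now suppose that $G$ is $d$-regular. To estimate $I$, define
\[
\Phi(n)=\min_{n\leq\abs{A}<\infty}\frac{\abs{\partial A}}{d},\qquad
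J(G)=\sum_{j\geq0}g\big(\Phi(2^{j-1}d)\big),\qquad
\sigma(n)=\sum_{j\geq0}g(2^{j-1}n).
\]
Note that $\kappa(G)=\Phi(d/2)$, and that $\sigma(n)\to0$ as $n\to\infty$. A set with $\abs{A}\leq d/2$ satisfies $\abs{\partial A}/d\geq\abs{A}/2$. Treating the sets with fewer than $d/2$ vertices separately from the others, we see that if $c_e\geq1/d$ for all $e$, then
\begin{equation}\label{eq:chain}
\sum_i g(w(A_i))\leq\sigma(n)+J(G)\quad\text{for every doubling sequence with }\abs{A_0}\geq n.
\end{equation}
Transitivity enters the upper bounds only through the next estimate.

\begin{proposition}\label{prop:iso}
If $G$ is transitive and has superlinear growth, then $\Phi(n)\geq\frac1{16}(n/d)^{1/5}$ for all $n\geq d/2$. Consequently, for such graphs $J(G)$ is bounded by a universal constant $J_0$, and $J(G)\to0$ as $\kappa(G)\to\infty$.
\end{proposition}

Theorem \ref{thm:order} follows by applying Corollary \ref{cor:peierls} to a closed cut of least weight, with single vertices as parts. To reach the constant $1$ we need $I$ to be small, and hence the parts to be large. We build them around the large clusters that exist at $p=(1+\eps)/d$. The difficulty is that a cut may run through regions that contain no such clusters. A separate application of Corollary \ref{cor:peierls} excludes this, and we arrive at the following result.

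\begin{theorem}\label{thm:regular}
For every $\eps\in(0,1)$ there is an $\eta>0$ such that, for all $d$, every $d$-regular graph with $J(G)\leq\eta$ has $p_c(G)\leq(1+3\eps)/d$.
\end{theorem}

\section{Proof of Theorem \ref{thm:count}}\label{sec:count}

Fix a candidate $S$ and put $\Pi=\partial S$. We condition on a value of $\xi\setminus\Pi$ for which $S$ is rigid. When a class $A$ is about to move, we write
\[
x=w(A),\quad y=c(\partial A\cap\Pi),\quad \pi=\frac1{2+\lambda x},\quad n=\abs{(\partial A\setminus\Pi)\cap\xi},\quad X=\abs{\partial A\cap\Pi\cap\xi}.
\]

We compare the contraction with a \emph{planted contraction}, in which both moves choose from $\partial A\setminus\Pi$ instead of $\partial A$. If $y>x/2$, the planted contraction makes a marked move. If $y\leq x/2$, it makes a marked move with probability $\pi\mathbf{1}_{n\geq1}$ and a weighted move otherwise. Its classes always lie on one side of $\Pi$. Thus $y>x/2$ means that $A$ is heavy, in which case $n\geq1$ by rigidity, and the process is well defined. Its trajectory, meaning the sequence of move types and selected edges, is independent of $\xi\cap\Pi$.

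For a step of a planted trajectory, let $\rho$ be the probability of that step in the true contraction, given $\xi$, divided by its probability in the planted one. Then
\[
\rho=\begin{cases}
\pi\, n/(n+X)&\text{if }y>x/2,\\
n/(n+X)&\text{for a marked move with }y\leq x/2,\\
(1-y/x)\left(1-\pi\mathbf{1}_{n=0,\,X\geq1}\right)&\text{for a weighted move.}
\end{cases}
\]
Let $\EE^*$ denote expectation over the planted trajectory and $\xi\cap\Pi$. Every planted trajectory leaves $S$ uncontested, so by Jensen's inequality
\begin{equation}\label{eq:jensen}
\PP(S\text{ is uncontested}\mid\xi\setminus\Pi)\geq\EE^*\prod_{\text{steps}}\rho\geq\exp\Big(-\EE^*\sum_{\text{steps}}\ln\frac1\rho\Big).
\end{equation}

Condition on the planted trajectory up to a given step. By independence and \eqref{eq:marks}, the mean of $X$ is at most $\lambda y$. We use that $(n+X)/n\leq1+X$ for $n\geq1$, and that $-\ln(1-u)\leq2u$ for $0\leq u\leq1/2$. If $y\leq x/2$, the mean of $\ln(1/\rho)$ is therefore at most
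\[
\pi\lambda y+\frac{2y}x+2\pi\lambda y\leq\frac{5y}x.
\]
If $y>x/2$, then by concavity of the logarithm the mean is at most
\[
\ln(2+\lambda x)+\ln(1+\lambda y)\leq\frac{4y}{x}\ln(2+\lambda x).
\]
Both bounds are at most $8y\ln(2+\lambda x)/x\leq8(1+2\ln\lambda)\,y\,g(x)$.

It remains to sum over the steps. A class that moves either becomes inactive or merges with a class at least as large as itself. Hence, for each vertex $v$, the classes containing $v$ that move form a doubling sequence. It follows that along every trajectory
\[
\sum_{\text{steps}}y\,g(x)\leq\sum_{e\in\Pi}c_e\sum_{v\in e}\ \sum_{\substack{A\ni v\\A\text{ moves}}}g(w(A))\leq2I\,w(S).
\]
The right-hand side of \eqref{eq:jensen} is thus at least $e^{-Lw(S)}$. Averaging over $\xi\setminus\Pi$ proves the theorem. \qed

\section{Proof of Proposition \ref{prop:iso} and Theorem \ref{thm:order}}\label{sec:order}

We use the inequality of Coulhon and Saloff-Coste \cite{CSC} in its version for transitive graphs \cite{LMS}. It states that if $R(n)$ is the least radius of a ball with at least $n$ vertices, then at least $\abs{A}/(2R(2\abs{A}))$ vertices of any finite non-empty set $A$ have a neighbor outside $A$. We combine this with a packing argument of a kind that also appears in \cite{BFT}.

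\begin{proof}[Proof of Proposition \ref{prop:iso}]
Let $V(r)$ be the size of a ball of radius $r$. By transitivity and compactness, $G$ contains a bi-infinite geodesic $(v_i)_{i\in\mathbb{Z}}$. As the growth is superlinear, there are vertices arbitrarily far from it. Given $r$, choose a vertex $u$ at distance exactly $2r+1$ from the geodesic, and label the geodesic so that $v_0$ is closest to $u$. The balls of radius $r$ around $u$, $v_0$, $v_{2r+1}$ and $v_{-2r-1}$ are disjoint, and lie within distance $3r+1$ of $v_0$. Hence $V(3r+1)\geq4V(r)$. Starting from $V(1)>d$, we get
\[
V\big((3^{j+1}-1)/2\big)\geq4^jd\qquad\text{for all }j\geq0.
\]

Let $A$ be finite with $\abs{A}\geq d/2$, and let $j\geq0$ be minimal with $4^jd\geq2\abs{A}$. Then $4^j\leq8\abs{A}/d$. Since $3\leq4^{4/5}$,
\[
2R(2\abs{A})\leq3^{j+1}\leq3\,(8\abs{A}/d)^{4/5}\leq16\,(\abs{A}/d)^{4/5}.
\]
This gives the bound on $\Phi$. In particular
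\[
J(G)\leq\sum_{j\geq0}g\Big(\max\Big\{\kappa(G),\ \tfrac1{16}2^{(j-1)/5}\Big\}\Big).
\]
The sum is bounded uniformly in $\kappa(G)$, and tends to $0$ as $\kappa(G)\to\infty$ by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
Choose a universal $\lambda\geq1$ such that $\lambda\geq32(1+2\ln\lambda)(\sigma(1)+J_0)$. Let $c_e=1/d$, and let $\xi$ be the set of open edges in percolation with $p=1-e^{-\lambda/d}\leq\lambda/d$. Fix a vertex $o$ and a finite set $\Lambda\ni o$. We take $B=\{o\}$, and the other vertices of $\Lambda$ as parts. By \eqref{eq:chain} we have $I\leq\sigma(1)+J_0$. Let $D_S$ be the event that $\partial S$ contains no open edge, so that $\PP(D_S)=e^{-\lambda w(S)}$.

If the cluster of $o$ is contained in $\Lambda$, then $D_S$ occurs for some candidate $S$. By Lemma \ref{lemma:basic} iii), such a candidate with minimal $w(S)$ is rigid. Corollary \ref{cor:peierls} with $b=\lambda$ shows that this has probability at most $e^{-\lambda/(2d)}$. The bound is less than $1$ and does not depend on $\Lambda$. Hence the cluster of $o$ is infinite with positive probability, and $p_c\leq\lambda/d$.
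\end{proof}

\begin{remark}
With $c_e=1$, the same proof gives $p_c<1$ for every graph in which $\abs{\partial A}\geq a\abs{A}^a$ for some $a>0$ and all finite $A$, as asked in \cite{BS}. This consequence does not need marked moves, and we make no claim of priority for it.
\end{remark}

\section{Proof of Theorem \ref{thm:regular}}\label{sec:regular}

Throughout this section $G$ is $d$-regular and $\eps\in(0,1)$. We need three lemmas. In the first one, it is important that $a$ does not depend on $k$.

\begin{lemma}\label{lemma:small}
There are $a,\alpha>0$, depending only on $\eps$, such that the following holds for percolation with $p=(1+\eps)/d$. If $1\leq k\leq\alpha d$ and $U\subseteq V$ is finite, then
\[
\PP(\text{all clusters meeting }U\text{ have fewer than }k\text{ vertices})\leq e^{-a\abs{U}}.
\]
\end{lemma}
\begin{proof}
Put $\theta=\eps-\ln(1+\eps)$, $\alpha=\theta/4$ and $\beta=\theta\alpha/8$. For a finite set $R$, let $W$ be the union of the clusters meeting $R$, and let $e(W)$ be the number of edges of $G$ inside $W$. Explore $W$ from $R$ in a fixed order, testing only edges that lead to vertices not yet reached. An exploration that terminates has found at most $\abs{W}$ open edges and at least $d\abs{W}-2e(W)$ closed ones. Since $(1-1/d)/(1-p)\geq e^{\eps/d}$, its probability at parameter $1/d$ is at least $e^Y$ times its probability at parameter $p$, where
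\[
Y=\theta\abs{W}-2\eps\,e(W)/d.
\]
Summing over all terminating explorations gives
\begin{equation}\label{eq:tilt}
\EE\big[e^Y\mathbf{1}_{\abs{W}<\infty}\big]\leq1.
\end{equation}
This remains true if $R$ is random and independent of the percolation. We let $R$ contain each vertex of $U$ independently with probability $\beta$.

Fix a configuration in which the clusters $K_1,\dots,K_N$ meeting $U$ all have fewer than $k$ vertices, and put $u_i=\abs{K_i\cap U}$. These clusters are included in $W$ independently, with probabilities $b_i=1-(1-\beta)^{u_i}$. Let $Q$ be the law under which the probabilities are instead $a_i=\min\{b_i,\alpha\}\geq\beta$. A vertex has fewer than $k$ neighbors in its own cluster, so
\[
\EE_Q[2e(W)]\leq\sum_ia_i\abs{K_i}(k+\alpha d),\qquad\text{and hence}\qquad \EE_QY\geq\frac\theta2\sum_ia_iu_i.
\]
Consider the relative entropy of $Q$ with respect to the true law. Cluster $i$ contributes nothing if $b_i\leq\alpha$. Otherwise it contributes at most $-\ln(1-b_i)\leq2\beta u_i=\theta a_iu_i/4$. By Jensen's inequality, the average of $e^Y$ over $R$ is therefore at least
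\[
\exp\Big(\frac\theta4\sum_ia_iu_i\Big)\geq e^{\theta\beta\abs{U}/4}.
\]
Together with \eqref{eq:tilt}, this proves the lemma with $a=\theta\beta/4$.
\end{proof}

A random edge set $F$ is \emph{$q$-spread} if $\PP(T\subseteq F)\leq q^{\abs{T}}$ for all finite $T\subseteq E$. To construct one we use the Lov\'asz local lemma in the form given in \cite{HSS}. Consider finitely many \emph{forbidden} events determined by independent variables, and write $\mathcal A\sim\mathcal A'$ if two events share a variable. Suppose that there are numbers $x(\mathcal A)\in(0,1)$ with $\PP(\mathcal A)\leq x(\mathcal A)\prod_{\mathcal A'\sim\mathcal A}(1-x(\mathcal A'))$ for every forbidden event $\mathcal A$. Then with positive probability no forbidden event occurs. Conditioned on this, any event $\mathcal B$ has probability at most $\PP(\mathcal B)\prod_{\mathcal A\sim\mathcal B}(1-x(\mathcal A))^{-1}$.

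\begin{lemma}\label{lemma:F}
If $d\geq2^{k+3}$, then $G$ has a $(4/d)$-spread random spanning subgraph $F$ with maximum degree at most $7$, all of whose components have at least $k$ vertices.
\end{lemma}
\begin{proof}
Let each vertex point to an independent, uniformly chosen neighbor. We forbid that seven given vertices all point to a given common neighbor. We also forbid that the pointers trace a given directed cycle of length $j$, for $2\leq j\leq k$. A forbidden event that involves $j$ pointers has probability $d^{-j}$, and we give it the number $x=(2/d)^j$. The sum of these numbers over the events that involve a given pointer is at most
\[
\frac{d^7}{6!}\Big(\frac2d\Big)^7+\sum_{j=2}^kd^{j-1}\Big(\frac2d\Big)^j\leq\frac12,
\]
so the corresponding product of the factors $1-x$ is at least $1/2$. The local lemma thus applies to any finite family of forbidden events. Conditioned on avoiding the family, any $j$ pointers take prescribed values with probability at most $(2/d)^j$. By compactness, there is a law with the same property under which no forbidden event occurs.

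Let $F$ consist of the edges used by pointers under this law. Distinct edges come from distinct pointers, and each edge has two orientations, so $F$ is $(4/d)$-spread. At most six pointers enter any vertex. Following the pointers from any vertex, we visit more than $k$ distinct vertices.
\end{proof}

Let $F_\delta$ be obtained from $F$ by keeping each edge independently with probability $\delta$. The next lemma is related to questions of Talagrand \cite{Tal}. We do not claim the idea of treating spread measures through the biased Walsh expansion, which we recall from recent work of C.~Li. We include a complete proof.

\begin{lemma}\label{lemma:thin}
Let $p\in(0,1)$. If $F$ is $q$-spread and $\delta\leq p/(p+q)$, then $F_\delta$ is stochastically dominated by percolation with parameter $p$.
\end{lemma}
\begin{proof}
It suffices to consider a finite ground set. Put $r=p/(q(1-p))$. Since $r/(1+r)\geq p/(p+q)$, we may assume that $\delta=r/(1+r)$. Let $\mu_p$ denote the product measure. For a function $h$ on the subsets of a finite set $H$, let $\hat h(T)$ be its coefficients in the orthonormal Walsh basis of $L^2(\mu_p)$. We use the Hilbert norm
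\[
\|h\|^2=\sum_{T\subseteq H}q^{-\abs{T}}\hat h(T)^2,
\]
for which $\langle1,h\rangle=\hat h(\emptyset)$. We claim that if $h$ vanishes outside a decreasing family $\mathcal D$, then
\begin{equation}\label{eq:walsh}
\hat h(\emptyset)^2\leq\mu_\delta(\mathcal D)\,\|h\|^2.
\end{equation}

This is trivial for $H=\emptyset$, and we use induction. Fix $e\in H$. Let $h_0,h_1$ and $\mathcal D_0\supseteq\mathcal D_1$ be the sections of $h$ and $\mathcal D$ in which $e$ is absent and present, respectively. Let $\mathcal V_i$ be the space of functions that vanish outside $\mathcal D_i$. By the induction hypothesis, the projection of $1$ onto $\mathcal V_i$ has squared norm $s_i\leq\mu_\delta(\mathcal D_i)$. Put $u=(1-p)h_0+ph_1\in\mathcal V_0$, and write $u=u'+u''$ with $u'\in\mathcal V_1$ and $u''\perp\mathcal V_1$. As $h_1\in\mathcal V_1$,
\[
\|h\|^2=\|u\|^2+\frac{p(1-p)}q\|h_1-h_0\|^2=\|u\|^2+r\|h_1-u\|^2\geq\|u'\|^2+(1+r)\|u''\|^2.
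\]
By the Cauchy--Schwarz inequality,
\[
\hat h(\emptyset)^2=\langle1,u\rangle^2\leq\big(\sqrt{s_1}\,\|u'\|+\sqrt{s_0-s_1}\,\|u''\|\big)^2\leq\Big(s_1+\frac{s_0-s_1}{1+r}\Big)\|h\|^2.
\]
The last bracket equals $\delta s_1+(1-\delta)s_0\leq\mu_\delta(\mathcal D)$, which proves \eqref{eq:walsh}.

Now let $f$ be the indicator of a decreasing family $\mathcal D$ on the ground set. Given $F$, let $h$ be the $\mu_p$-average of $f$ over the coordinates outside $F$. Then $h$ vanishes on the subsets of $F$ that are not in $\mathcal D$, so \eqref{eq:walsh} gives
\[
\mu_p(\mathcal D)\leq\PP(F_\delta\in\mathcal D\mid F)^{1/2}\Big(\sum_{T\subseteq F}q^{-\abs{T}}\hat f(T)^2\Big)^{1/2}.
\]
Since $F$ is $q$-spread, the sum has mean at most $\sum_T\hat f(T)^2=\mu_p(\mathcal D)$. Taking expectations and using Cauchy--Schwarz once more, we obtain $\mu_p(\mathcal D)\leq\PP(F_\delta\in\mathcal D)$.
\end{proof}

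\begin{proof}[Proof of Theorem \ref{thm:regular}]
We first fix the constants. Let $a$ and $\alpha$ be as in Lemma \ref{lemma:small}, and put $\delta=\eps/5$. Choose an integer $m$ such that
\[
e^{-am/2}\leq\frac18\qquad\text{and}\qquad(1+\log_2m)\,g(m)+\sigma(m)\leq\frac a{20000}.
\]
Put $\gamma=\delta^{112m^2+2}/(1032m^4)$, and choose an integer $k\geq m$ with $\sigma(k)\leq\gamma/64$. Since $\Phi(d/2)\leq d$, we always have $J(G)\geq g(d)$. We can therefore choose $\eta\leq\min\{a/20000,\gamma/64\}$ so small that $J(G)\leq\eta$ forces $d\geq\max\{2^{k+3},k/\alpha\}$.

Suppose that $J(G)\leq\eta$ and $p_c>(1+3\eps)/d$. Let $\omega_1$ and $\omega_2$ be percolation configurations with parameters $(1+\eps)/d$ and $\eps/d$, and let $F$ be as in Lemma \ref{lemma:F}. We take $\omega_1$, $\omega_2$ and $(F,F_\delta)$ independent, and put $\zeta=\omega_2\cup F_\delta$. By Lemma \ref{lemma:thin}, $F_\delta$ is dominated by percolation with parameter $\eps/d$. Hence all clusters of $\omega_1\cup\zeta$ are almost surely finite.

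\medskip\noindent\emph{Step 1: pieces and blocks.}
Consider a graph of maximum degree at most $7$ whose components have at least $n$ vertices. Its vertices can be partitioned into connected sets with between $n$ and $8n^2$ elements. Indeed, choose greedily a maximal family of disjoint connected sets of size $n$. Each component of the remainder has fewer than $n$ vertices, and we add it to an adjacent member of the family.

We apply this to $F$ with $n=k$, and call the resulting sets \emph{districts}. We then apply it inside each district with $n=m$, and call the resulting sets \emph{pieces}. Both partitions depend only on $F$. Let $F_0$ be the set of edges of $F$ that have both endpoints in the same piece, and use the weights
\[
c_e=\begin{cases}m&\text{if }e\in F_0,\\1&\text{if }e\in F\setminus F_0,\\1/d&\text{otherwise.}\end{cases}
\]

A vertex is \emph{big} if its $\omega_1$-cluster has at least $k$ vertices. A piece is \emph{good} if it contains a big vertex, and \emph{bad} otherwise. Split each good piece into $F_0$-connected \emph{cells}, each containing exactly one big vertex. In each district that has a good piece, add the bad pieces one at a time to cells of that district to which they are joined by an edge of $F$. We now define \emph{blocks} of two kinds:
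\begin{itemize}
\item for each $\omega_1$-cluster with at least $k$ vertices, the union of the cells of its vertices,
\item each district that contains no big vertex.
\end{itemize}
The blocks partition $V$, and no bad piece is split between blocks. Every block is finite, has at least $k$ vertices, and induces a connected subgraph of $\omega_1\cup F$.

\medskip\noindent\emph{Step 2: a minimal cut.}
For an edge $e$, let $T_e$ consist of $e$ and all edges of $F_0$ in the pieces of its endpoints. We call $e$ \emph{eligible} if these pieces are good, and \emph{live} if in addition $T_e\subseteq\zeta$. If a live edge joins two blocks, then both are of the first kind, and their $\omega_1$-clusters lie in the same cluster of $\omega_1\cup\zeta$. Therefore only finitely many blocks can be reached from any block along live edges.

Since $J(G)<\infty$, we have $\Phi(n)\to\infty$. Fix a finite set $B$ so large that
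\begin{equation}\label{eq:B}
e^{-a\Phi(\abs{B})/128}+e^{-\gamma\Phi(\abs{B})/2}<\frac12.
\end{equation}
For a finite set $\Lambda\supseteq B$, call $S$ \emph{sealed} if $B\subseteq S\subseteq\Lambda$, the set $S$ is a union of blocks, and $\partial S$ contains no live edge. By the previous paragraph, we can fix $\Lambda$ so that a sealed set exists with probability at least $1/2$. On this event, let $S^*$ be a sealed set that minimizes $w$.

We distinguish two cases according to whether the ineligible edges of $\partial S^*$ carry at least half of its weight. Steps 3 and 4 bound the probabilities of these cases by the two terms in \eqref{eq:B}. This is a contradiction, and proves the theorem.

\medskip\noindent\emph{Step 3: at least half of the weight is ineligible.}
Condition on $F$. We use the setting of Section \ref{sec:contraction} with the vertices of $\Lambda\setminus B$ as parts, $\xi=\omega_1\cup\omega_2\cup F$ and $\lambda=3$.

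In this setting $S^*$ is rigid. Otherwise, take $A$ as in Lemma \ref{lemma:basic} iii). Each block lies on one side of $\partial S^*$ and is connected in $\xi$, while $\partial A\setminus\partial S^*$ contains no edge of $\xi$. Hence $A$ is a union of blocks. Since live edges belong to $\xi$, the set $S^*\triangle A$ is sealed, contrary to minimality.

A non-empty set with fewer than $m$ vertices splits some piece, so its boundary has weight at least $m$. A doubling sequence contains at most $1+\log_2m$ such sets. By \eqref{eq:chain},
\[
I\leq(1+\log_2m)\,g(m)+\sigma(m)+\eta\leq a/10000.
\]

For a candidate $S$ and a piece $P$, let $b_P$ be the weight of the edges of $\partial S\setminus F_0$ that have an endpoint in $P$. Then $b_P\leq8\abs{P}$ and $\sum_Pb_P\leq2w(S)$. The event
\[
D_S=\Big\{\sum_{P\text{ bad}}b_P\geq w(S)/2\Big\}
\]
is decreasing in $\omega_1$. Bad pieces are not split by $S^*$, so no ineligible edge of $\partial S^*$ belongs to $F_0$. Thus $D_{S^*}$ occurs in the present case.

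Put $t=a/16$, so that $e^{tb_P}-1\leq tb_Pe^{a\abs{P}/2}$. Expanding the first product below and applying Lemma \ref{lemma:small} to each union of pieces, we get
\begin{align*}
\EE\exp\Big(t\sum_{P\text{ bad}}b_P\Big)
&=\EE\prod_P\big(1+(e^{tb_P}-1)\mathbf{1}_{P\text{ bad}}\big)
\leq\prod_P\big(1+(e^{tb_P}-1)e^{-a\abs{P}}\big)\\
&\leq\exp\big(2te^{-am/2}w(S)\big)\leq e^{tw(S)/4}.
\end{align*}
By Markov's inequality, $\PP(D_S)\leq e^{-aw(S)/64}$. As $a/64\geq32(1+2\ln3)I$, Corollary \ref{cor:peierls} shows that this case has probability at most $e^{-a\Phi(\abs{B})/128}$.

\medskip\noindent\emph{Step 4: more than half of the weight is eligible.}
Condition on $F$ and $\omega_1$, which determine the blocks and the eligible edges. We use the setting of Section \ref{sec:contraction} a second time. The role of $B$ is played by the union of the blocks that meet $B$, and the parts are the other blocks contained in $\Lambda$. We take $\xi=\zeta$ and $\lambda=1$. Edges belong to $\zeta$ independently, and
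\[
\delta c_e/m\leq\PP(e\in\zeta)\leq c_e.
\]
Live edges belong to $\zeta$, so $S^*$ is rigid by minimality and Lemma \ref{lemma:basic} iii). By \eqref{eq:chain} we have $I\leq\sigma(k)+\eta\leq\gamma/32$.

Let $S$ be a candidate for which the eligible edges of $\partial S$ have weight more than $w(S)/2$. Let $D_S$ be the decreasing event that none of these edges is live. For all other candidates, put $D_S=\emptyset$. Janson's inequality \cite[Theorem 2.14]{JLR} states that $\PP(D_S)\leq e^{-\mu^2/(2\Delta)}$, where
\[
\mu=\sum_e\PP(T_e\subseteq\zeta),\qquad\Delta=\sum_{(e,e'):\,T_e\cap T_{e'}\neq\emptyset}\PP(T_e\cup T_{e'}\subseteq\zeta).
\]
Here $e$ and $e'$ run over the eligible edges of $\partial S$, and $e=e'$ is allowed.

A piece contains at most $28m^2$ edges of $F_0$, so $\mu\geq\delta^{56m^2+1}w(S)/(2m)$. If $T_e$ and $T_{e'}$ intersect, then $e'$ is incident to one of the at most $16m^2$ vertices in the pieces of the endpoints of $e$. Every vertex has expected degree at most $8$ in $\zeta$. Hence
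\[
\Delta\leq\sum_e\PP(e\in\zeta)\,(1+128m^2)\leq129m^2\,w(S).
\]
It follows that $\PP(D_S)\leq e^{-\gamma w(S)}$. As $\gamma\geq32I$, Corollary \ref{cor:peierls} shows that this case has probability at most $e^{-\gamma\Phi(\abs{B})/2}$.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp} and Corollary \ref{cor:examples}}\label{sec:sharp}

It remains to understand the graphs for which $\kappa$ is bounded. We adapt the classical argument of Mader \cite{Mader} on the edge connectivity of transitive graphs.

\begin{lemma}\label{lemma:atoms}
Let $K\geq1$, and let $G$ be transitive with $\kappa(G)\leq K$ and $d\geq8K$. Then $V$ has a partition, invariant under all automorphisms, into sets with between $d/2$ and $Kd$ vertices, such that every vertex has at most $2K$ neighbors outside its own set.
\end{lemma}
\begin{proof}
Every finite set $X$ satisfies $\abs{\partial X}\geq\abs{X}(d-\abs{X})$. Hence $\abs{\partial X}\leq Kd$ implies that $\abs{X}\leq2K$ or $\abs{X}\geq d-2K$. Let $A$ be a smallest set attaining the minimum that defines $\kappa(G)$. Then $\abs{A}\geq d-2K$.

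Suppose that an automorphism maps $A$ to a set $A'\neq A$ that intersects $A$. We have
\[
\abs{\partial(A\cap A')}+\abs{\partial(A\cup A')}\leq2\abs{\partial A},\qquad
\abs{\partial(A\setminus A')}+\abs{\partial(A'\setminus A)}\leq2\abs{\partial A}.
\]
The first inequality gives $\abs{\partial(A\cap A')}\leq\abs{\partial A}$. By the choice of $A$ this forces $\abs{A\cap A'}<d/2$, and hence $\abs{A\cap A'}\leq2K$. The sets $A\setminus A'$ and $A'\setminus A$ then have at least $d-4K\geq d/2$ vertices. By the second inequality both attain the minimum, which contradicts the choice of $A$.

The images of $A$ therefore partition $V$. By transitivity, all vertices have the same number $h$ of neighbors outside their own set, and $h\geq1$ since $G$ is connected. From $h\abs{A}\leq Kd$ we get $\abs{A}\leq Kd$ and $h\leq2K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
If $\kappa(G_n)\to\infty$, then $J(G_n)\to0$ by Proposition \ref{prop:iso}. Theorem \ref{thm:regular} and \eqref{eq:lower} then give $d(G_n)p_c(G_n)\to1$.

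For the converse, we show that for each $K\geq1$ the product $d\,p_c$ is bounded away from $1$ among transitive graphs with $\kappa\leq K$. By \eqref{eq:lower} we may assume that $d$ is large in terms of $K$. Let $A$ be one of the sets from Lemma \ref{lemma:atoms}, and let $o\in A$. By Hammersley's criterion, see \cite{DCT}, we have $p\leq p_c$ whenever
\[
\varphi:=p\sum_{xy\in\partial A,\ x\in A}\PP(o\text{ is joined to }x\text{ by an open path inside }A)<1.
\]

Take $p=(1+\eps)/d$ with $\eps=1/(20K^2)$. The cluster of $o$ is dominated by a Galton--Watson tree with $\operatorname{Bin}(d,p)$ offspring. This law converges to the Poisson law with mean $1+\eps$, for which the survival probability is less than $2\eps$. Hence there is an $s=s(K)$ such that, for large $d$, the cluster of $o$ has more than $s$ vertices with probability at most $3\eps$. It follows that
\[
\varphi\leq\frac2d\cdot2K\cdot(s+3\eps Kd)=\frac{4Ks}d+\frac35,
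\]
which is less than $1$ for large $d$. Thus $d\,p_c\geq1+1/(20K^2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
Suppose that $\kappa(G_n)\leq K$ for arbitrarily large $n$, and consider the partition from Lemma \ref{lemma:atoms}.

In case i), some edge $uv$ of $G$ joins two different sets. Every other vertex within $G$-distance $n-1$ of $u$ is adjacent in $G^{(n)}$ to both $u$ and $v$, and lies outside the set of at least one of them. There are thus at most $4K$ such vertices, which is false for large $n$.

In case ii), the set $A$ that contains the identity satisfies $xA=A$ for all $x\in A$. It is therefore a non-trivial finite subgroup, which is impossible.

In case iii), there are edges inside the sets as well as edges between them, and no automorphism maps an edge of one kind to an edge of the other.

Hence $\kappa(G_n)\to\infty$ in each case, and Theorem \ref{thm:sharp} applies.
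\end{proof}

\end{document}
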